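\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\bc}{\mathbf c}
\newcommand{\bU}{\mathbf U}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Finite-time energy loss for water waves]{Finite-time energy loss for
three-dimensional water waves with a connected free surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

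\begin{abstract}
We prove that a smooth solution of the three-dimensional gravity water
wave equations can lose all but an arbitrarily small part of its energy
at the first singular time. The flow is irrotational and unforced, and
there is no surface tension. Before the singular time the free surface
is connected, embedded and isotopic to the flat surface. The same result
holds for a drop diffeomorphic to a ball. The singularity is the closure
of an air channel that is open to the atmosphere. The channel may follow
any smooth arc, it closes simultaneously on any prescribed compact subset
of the interior of that arc, and no symmetry is assumed. We determine the
collapse law and the blow-up rates of the velocity and its gradient, and
we identify the lost energy as a continuous density times length on the
collapse set. The main tool is an energy for the linearized equations that
grows at most like a power of the logarithm of the time to collapse,
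uniformly in the frequency.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A smooth water wave conserves its energy. At a first singular time its
velocity therefore has weak limits in $L^2$, and one may ask whether such
a limit retains the energy. At a splash singularity it does. Luo and Yang
\cite{LY1} recently constructed free-boundary Euler flows for which it
does not. In their examples, as in Rayleigh's spherical collapse
\cite{Ray}, the energy is focused by the disappearance of a sealed vacuum
cavity. This leaves the question open for the water wave problem in its
usual form, in which a single connected surface separates the liquid from
the atmosphere.

We show that energy can be lost in that problem too. Neither an enclosed
cavity nor any nontrivial topology is needed. The solutions contain a
narrow channel of air, connected to the atmosphere, whose walls meet along
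a whole arc at one instant.

We treat two settings together. For \emph{water waves}, the ambient space
is $(\R^2/L\mathbb Z^2)\times(0,\infty)$, with a rigid bottom at $x_3=0$
and gravity $g\ge0$. For \emph{drops}, it is $\R^3$ and $g=0$. A
\emph{fluid domain} is a bounded connected smooth open set whose boundary
in the ambient space, the free surface, is compact and connected. For
water waves the domain is required to contain a layer along the bottom.
The velocity is $v=\nabla\phi$, and the equations for the domain
$\Omega_t$ with free surface $\Gamma_t$ are
\begin{equation}\label{eq:ww}
\begin{cases}
\Delta\phi=0&\text{in }\Omega_t,\\
\partial_t\phi+\frac12|\nabla\phi|^2+gx_3=0&\text{on }\Gamma_t,\\
\mathcal V=\partial_{\mathbf n}\phi&\text{on }\Gamma_t,\\
\partial_3\phi=0&\text{on the bottom, if there is one.}
\end{cases}
\end{equation}
Here $\mathbf n$ is the outward unit normal and $\mathcal V$ is the normal
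velocity of $\Gamma_t$. Velocities are extended by zero outside the fluid,
and $|\nabla v|$ denotes the operator norm.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\Omega^\flat$ be a fluid domain, and let $\bc:I\to\Omega^\flat$ be a
smooth embedded arc, parametrized by arclength on a compact interval. Let
$K$ be a nonempty compact subset of the interior of $I$, let
$\mathfrak e$ be a smooth positive function on $I$, and let
$\varepsilon>0$. There is a smooth solution of \eqref{eq:ww} on an
interval $[0,T)$, $T<\varepsilon$, whose domains $\Omega_t$ are isotopic
to $\Omega^\flat$, lie in its $\varepsilon$-neighbourhood, and satisfy
$|\Omega_t\triangle\Omega^\flat|<\varepsilon$. There is also a positive
continuous function $\mathfrak e_*$ on $K$, with
$|\mathfrak e_*-\mathfrak e|<\varepsilon$, such that the following
statements hold as $t\uparrow T$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
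\item \textbf{Geometry.} Locally away from $\bc(K)$, the domain and the
velocity converge smoothly up to the boundary to limits $\Omega_*$ and
$v_*$. In tubular coordinates $(r,\theta,z)$ about $\bc$, the free surface
is a graph $r=h(t,\theta,z)$. The limit of $h$ is a smooth function of $z$
that vanishes exactly on $K$. Uniformly in $\theta$ and in $z\in K$,
\begin{equation}\label{eq:law}
h(t,\theta,z)\sim2^{3/4}\Bigl(\frac{\mathfrak e_*(z)}{\pi}\Bigr)^{1/4}
(T-t)^{1/2}\,|\log(T-t)|^{-1/4}.
\end{equation}
\item \textbf{Blow-up.} On the part of $\Gamma_t$ over $K$ one has
$|v|\sim h/(2(T-t))\to\infty$, and the absolute value of the sum of the
principal curvatures is asymptotic to $1/h$. Moreover,
\[
(T-t)\|\nabla v(t)\|_{L^\infty(\Omega_t)}\longrightarrow\tfrac12 .
\]
\item \textbf{Energy.} One has $v(t)\rightharpoonup v_*$ in $L^2$, and
\begin{equation}\label{eq:defect}
\tfrac12|v(t)|^2\,dx\ \overset{*}{\rightharpoonup}\
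\tfrac12|v_*|^2\,dx+\bc_\#\bigl(\mathfrak e_*\mathbf 1_K\,dz\bigr),
\qquad \tfrac12\int|v_*|^2\,dx<\varepsilon .
\end{equation}
\end{enumerate}
\end{theorem}

For water waves, the conserved energy relative to still water of the same
volume is
\[
\mathsf E(\Omega,v)=\frac12\int_\Omega|v|^2\,dx
+g\int_\Omega x_3\,dx-\frac{g|\Omega|^2}{2L^2}\ \ge0 .
\]
Apply Theorem~\ref{thm:main} with $\Omega^\flat$ a flat layer, $K$ an
interval and $\mathfrak e$ a large constant. The potential energy of
$\Omega_*$ is then $O(\varepsilon)$, and we obtain the following.

\begin{corollary}
Fix the period, the gravity and a flat layer of water. For any
$E_0,\varepsilon>0$ there is a smooth solution of the water wave
equations on a finite interval $[0,T)$, with domains isotopic to that
layer, such that
\[
\mathsf E(\Omega_t,v(t))\ge E_0\quad(0\le t<T),
\qquad \mathsf E(\Omega_*,v_*)<\varepsilon .
\]
In particular, the velocity has no extension to $t=T$ that is strongly
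continuous in $L^2$.
\end{corollary}

\begin{remark}
When $\Omega^\flat$ is a ball, the theorem gives a contractible drop that
loses energy. The singular set may be a Cantor set, and energy is lost
exactly when $K$ has positive length. Since the arc is arbitrary, the
defect measures in \eqref{eq:defect} are weak-$*$ dense among the finite
positive measures on $\overline{\Omega^\flat}$.
\end{remark}

\begin{remark}
The theorem has three limitations. The initial surface is overhanging
and is not a graph. Surface tension, which is allowed in \cite{LY1}, is
not covered. No stability is claimed, and one should expect simultaneous
closure along an arc to be destroyed by perturbations.
\end{remark}

\subsection{Relation to previous work}

\subsubsection{Cavity collapse}
The closest result is that of Luo and Yang \cite{LY1}. Their fluid is an
axisymmetric solid torus with a toroidal cavity, and the whole inner
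boundary shrinks to a circle. They prove the law \eqref{eq:law} with a
constant density, together with the concentration of energy on the circle.
Their sequel \cite{LY2} adds vorticity in the same geometry. We take from
\cite{LY1} the mechanism of focusing by a thin tube and the plan of
solving from the singular time. The logarithmic law goes back to formal
work on bubble necks \cite{Gor}, and a nonlocal slender-body model for an
open neck was studied formally in \cite{EFLS}. The reduced system in
Section~\ref{sec:approx} is a model of the same kind. It is arranged so
that a prescribed set of cross-sections closes at the same moment.

\subsubsection{Singularities of a connected surface}
Splash and splat singularities were constructed by Castro, C\'ordoba,
Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG}, and in three
dimensions by Coutand and Shkoller \cite{CS}. The velocity remains smooth
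in those examples. Carballeira, Castro-L\'opez, Garc\'ia-Ju\'arez,
G\'omez-Serrano and Pasquariello \cite{Car} construct planar capillary
waves that form a corner self-similarly. Their velocity becomes unbounded
but converges strongly in $L^2$. Continuation criteria are given in
\cite{IPTT,HLY}. We know of no earlier water wave or drop, with connected
free surface and smooth data, that loses energy at its first singular
time.

\subsubsection{Energy measures}
For the Euler equations on a fixed domain, the limit of $|v|^2dx$ at a
first singular time is studied in \cite{Shv,LS}. Chae and Wolf \cite{CW}
exclude atoms in this limit under the bound $|\nabla v|\le C/(T-t)$. Our
solutions satisfy this bound, and their defect is carried by a curve.

\subsubsection{Methods}
The positivity of the Taylor coefficient is due to Wu \cite{Wu}. The good
unknown and the Nash--Moser method were used for free surfaces by Lannes
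\cite{Lan}; see also Lindblad \cite{Lin}. Our iteration follows Saint
Raymond \cite{SR}, with an approximate inverse as in Zehnder \cite{Zeh}.
Correcting an approximate solution from the blow-up time is a method
going back to Merle \cite{Mer}.

\subsection{Mechanism and proof strategy}

Reverse time, so that the channel opens at $t=0$, and put
$\tau=\log(1/t)$. A channel of radius $h$ with radial velocity $q/r$ obeys
$\partial_th^2=2q$. It carries an energy of about $\pi q^2\log(1/h)$ per
unit length, and approximate conservation of this quantity gives
\eqref{eq:law}.

In \cite{LY1} the collapsing surface has a single scale and is separated
from the rest of the boundary, and the errors are powers of the radius. A
connected surface must instead contain every radius between $\sqrt t$ and
one. The transition region moves, it interacts nonlocally with the rest
of the channel, and the resulting corrections decay only like powers of
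$1/\tau$. The proof is organized so that all losses are also powers of
$\tau$.

\medskip
\noindent\emph{Step 1. Choose an infinitely flat cusp.}
The limiting radius is $e^{-1/d}$, where $d$ is smooth and vanishes
exactly on $K$. In the coordinate $y=\log r$, each derivative of the
geometry and each elliptic estimate then costs a power of $\tau$.
Curvature of the arc and gravity produce errors that are powers of $t$.

\medskip
\noindent\emph{Step 2. Solve a two-point problem in time.}
We prescribe the shape at $t=0$ and the energy density at a positive
time. This allows the limiting density to be rough while the solution
stays smooth for $t>0$. A contraction gives an approximate solution whose
scaled residual is $O(\tau^{-N})$ for every $N$.

\medskip
\noindent\emph{Step 3. Remove the power growth from the linearized energy.}
Since $|\nabla v|\sim1/(2t)$, the standard energy estimate loses a power
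of $t$, and the residual cannot pay for this. We add a cross term
weighted by the expansion rate $\gamma$ of the channel. The derivative of
this term contains the harmonic extension of $\gamma$, which dominates
$|\nabla v|$ by the maximum principle. Together with a one-sided bound on
the time derivative of the Taylor coefficient, this reduces the growth
rate from $C/t$ to $C/(t\tau)$.

\medskip
\noindent\emph{Step 4. Correct the solution and compute the defect.}
A Nash--Moser iteration removes the residual. Matching upper and lower
bounds for the Dirichlet integral then give \eqref{eq:defect}.

\medskip
\noindent\textbf{Organization of the paper.}
Sections~\ref{sec:DN}, \ref{sec:dyn}, \ref{sec:energy} and
\ref{sec:limit} carry out these four steps in order.

\section{Dirichlet--Neumann analysis in a degenerating channel}\label{sec:DN}

The equations are invariant under $(t,\phi)\mapsto(T-t,-\phi)$. From now
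on the singular time is $t=0$, and $\tau=\log(1/t)$ is large. A dot
denotes $\partial_t$, so $\partial_\tau=-t\partial_t$. Constants implicit
in $\lesssim$ and $\asymp$ may depend on the order of differentiation.
\emph{An exponent $C$ in $\tau^C$ never depends on that order.}

\subsection{Coordinates and scales}

Prolong $\bc$ slightly at one end, and at the other end until it meets the
free surface of $\Omega^\flat$ transversally, keeping it embedded. Remove
from $\Omega^\flat$ a thin round tube about this arc, with a rounded end
and a rounded rim. The result is a fluid domain $\Omega^\circ$ isotopic
to $\Omega^\flat$. Let $\Sigma$ be its free surface, and call the part of
$\Sigma$ around $\bc(I)$ the \emph{neck}. After changing the unit of
length, the tube has radius one and $|\bc''|\le\frac12$. A parallel normal
frame gives tubular coordinates with metric
\[
dr^2+r^2d\theta^2+\kappa^2dz^2,\qquad
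\kappa=1-r\,\bc''(z)\cdot\mathbf e_r .
\]
Choose a smooth function $0<\rho\le1$ on $\Sigma$ that equals one on the
neck and is small outside a slightly longer piece of the round tube. Then
\[
(y,p)\longmapsto p+(1-e^y)\rho(p)\mathbf n(p),\qquad y\le0,\ p\in\Sigma,
\]
parametrizes a collar on the air side of $\Sigma$, and $r=e^y$ over the
neck. Fix an area form $dp$ on $\Sigma$ equal to $d\theta\,dz$ on the
neck. Write the volume form as $J\,dy\,dp$, so that $J=\kappa e^{2y}$ over
the neck. Divergences on $\Sigma$ refer to $dp$. A bar denotes the mean in
$\theta$.

Choose $d\in C^\infty(\Sigma)$ with $0\le d\le\frac14$ that depends only on
$z$ on the neck and vanishes exactly over $K$. Our domains are
\[
\Omega_w=\Omega^\circ\cup\{w(p)<y\le0\},\qquad
w\in C^\infty(\Sigma),\quad -1/d-1\le w\le-2 .
\]
They are isotopic to $\Omega^\flat$, and they are as close to it as
Theorem~\ref{thm:main} requires if the tube and the collar were chosen
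thin. Functions on the free surface $\Gamma_w=\{y=w\}$ are regarded as
functions on $\Sigma$.

Let $\tilde f$ be the harmonic extension of $f$ to $\Omega_w$, with the
Neumann condition on the bottom. Define the Dirichlet form and the
symmetric flux operator $\cG=\cG_w$ by
\[
\cD(f)=\int_{\Omega_w}|\nabla\tilde f|^2\,dx=\int_\Sigma f\,\cG f\,dp .
\]
If $f$ and $w$ are extended independently of $y$, then on $\Gamma_w$
\begin{equation}\label{eq:flux}
-\cG f=\iota\,\partial_y\tilde f+J\,\nabla(y-w)\cdot\nabla f,
\qquad \iota=J|\nabla(y-w)|^2 .
\end{equation}
Over the neck, the Dirichlet integral is
\begin{equation}\label{eq:neckform}
\int\bigl(\kappa u_y^2+\kappa u_\theta^2+\kappa^{-1}e^{2y}u_z^2\bigr)
\,dy\,d\theta\,dz .
\end{equation}
If $w_\theta=0$ there, then $\iota=\kappa+\kappa^{-1}e^{2w}w_z^2$, and the
last term in the formula for $-\cG f$ is $-\kappa^{-1}e^{2w}w_zf_z$.

A family $f(\tau)\in C^\infty(\Sigma)$ is \emph{tempered} if, for some
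$a$, one has $\|f\|_{C^j}\lesssim\tau^{a(j+1)}$ for every $j$. We write
\[
f\approx f'\quad\text{if }|f-f'|=O(\tau^{-N}),\qquad
f\preceq f'\quad\text{if }f\le f'+O(\tau^{-N}),
\]
uniformly on the set under consideration, for every $N$. By interpolation,
a tempered family with $f\approx0$ on $\Sigma$ is $O(\tau^{-N})$ in every
$C^j$ norm.

Fix a smooth nonincreasing function $\chi_0$ equal to one on $[0,3]$ and
to zero on $[4,\infty)$. Put
\begin{equation*}
\begin{gathered}
A_0=e^{-2/d}+t,\qquad \Lambda_0=-\tfrac12\log A_0,\qquad
\omega=(t/A_0)^{1/2},\\
\chi=\chi_0(\tau d),\qquad \cT=\{\tau d\le5\}.
\end{gathered}
\end{equation*}
The \emph{thin zone} $\cT$ lies in the neck. Distinguishing the cases
$1/d\le\tau$ and $1/d>\tau$ gives $|\nabla^jA_0|\lesssim\tau^{2j}A_0$. The
same bound holds with $t$ replaced by $t\tau^{-1/2}$ in $A_0$. Hence
$\Lambda_0$ and $\omega$ are tempered. Also
\begin{equation}\label{eq:zones}
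\Lambda_0\asymp\min(\tau,1/d),\qquad
\omega\le t^{1/6}\quad\text{on }\operatorname{supp}(1-\chi).
\end{equation}

\subsection{Elliptic estimates with logarithmic losses}

Choose finitely many vector fields $Z_i$ spanning $T\Sigma$, each of which
equals $\partial_\theta$, $\partial_z$ or $0$ near $\{d=0\}$. Let
$Z^\alpha$ denote a product of $|\alpha|$ of them, and $\hat Z^\alpha$ the
corresponding product of the operators $Z_i+\dv Z_i$. For $\nu\ge1$ put
$\|f\|_{k,\nu}=\|f\|_{H^k}+\nu^k\|f\|_{L^2}$.

We flatten $\Omega_w$ onto $\Omega_{-1}$ by the substitution
$y=s+\vartheta(s)(w+1)$, $-1\le s\le0$. Here $\vartheta$ is smooth and
nonincreasing, $\vartheta(-1)=1$, and $\vartheta=0$ near $0$. Thus
$y_s\ge1$.

\begin{lemma}\label{lem:elliptic}
For each $a\ge1$ there is $C$ with the following property. Suppose that
$k\ge3$, $\nu\ge\tau^C$ and $\|w\|_{C^{j+2}}\lesssim\tau^a\nu^j$ for
$0\le j\le k$. Then
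\begin{equation}\label{eq:forms}
\begin{gathered}
\cD(f)\lesssim\tau^C\|f\|_{H^{1/2}}^2,\qquad
\cD(f_1f)\lesssim\tau^C\|f_1\|_{C^1}^2\bigl(\cD(f)+\|f\|_{L^2}^2\bigr),\\
|D_w\cD(f)[\xi]|\lesssim\tau^C\|\xi\|_{C^1}\cD(f).
\end{gathered}
\end{equation}
For $|\alpha|=l\le k$,
\begin{equation}\label{eq:comm}
\|\hat Z^\alpha\cG f-\cG Z^\alpha f\|_{L^2}\lesssim\tau^C\nu^{-1/2}\cD_l,
\qquad
\cD_l:=\sum_{|\alpha'|\le l}\nu^{l-|\alpha'|}\cD(Z^{\alpha'}f)^{1/2}.
\end{equation}
For $i\le2$, with norms taken on the level sets of $s$,
\begin{equation}\label{eq:ext}
\sup_s\|\partial_y^i\tilde f\|_{k-3,\nu}\lesssim\tau^C\|f\|_{k+1,\nu}.
\end{equation}
The flattened extension is holomorphic in $w$ for
$\|\operatorname{Im}w\|_{C^1}\le\tau^{-C}$, and \eqref{eq:ext} holds for
such $w$.
\end{lemma}

\begin{proof}
\emph{Step 1. The flattened form.}
Write the Dirichlet integral on $\Omega_{-1}$ as $\int\mathsf A(du,du)$,
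with the volume density included in $\mathsf A$. By \eqref{eq:neckform},
over the neck $\mathsf A$ is a quadratic form in $(u_s,u_\theta,e^yu_z)$.
Its matrix and the inverse of that matrix are polynomials in $y_s^{\pm1}$,
$y_\theta$, $y_z$, $e^y$ and $\kappa^{\pm1}$. Away from $\{d=0\}$ the
coordinate $y$ is bounded, and $\mathsf A$ has ellipticity constants
$\tau^{\pm C}$.

Extend the $Z_i$ independently of $s$, and then smoothly into
$\Omega^\circ$ so that they vanish near the bottom. Let
$\mathcal L^\alpha$ be the corresponding products of Lie derivatives.
Differentiating $\mathsf A$ in $\theta$, $z$ or $w$ gives a form in the
same three variables, because $\partial e^y=e^y\partial y$. A derivative
of $(y,\nabla y)$ of order $j\ge1$ is $O(\tau^a\nu^{j-1})$. Since
$\nu\ge\tau^a$, it follows that
\begin{equation}\label{eq:Lie}
|\mathcal L^\alpha\mathsf A|\lesssim\tau^C\nu^{|\alpha|-1}\mathsf A
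\quad(1\le|\alpha|\le k+1),\qquad
|D_w\mathsf A[\xi]|\lesssim\tau^C\|\xi\|_{C^1}\mathsf A .
\end{equation}
The Dirichlet principle now gives \eqref{eq:forms}. For the first bound
use a fixed extension operator, and for the second use the competitor
$f_1\vartheta(s)\tilde f$.

\emph{Step 2. Tangential derivatives.}
Let $u$ and $u_\alpha$ be the flattened extensions of $f$ and
$Z^\alpha f$. Measure differentials in the $L^2$ norm given by
$\mathsf A$, and vector densities in the dual norm. Put
\[
R_\alpha=\mathcal L^\alpha(\mathsf A\,du)-\mathsf A\,dZ^\alpha u,\qquad
X_\alpha=\mathcal L^\alpha(\mathsf A\,du)-\mathsf A\,du_\alpha .
\]
The field $X_\alpha=R_\alpha+\mathsf A\,d(Z^\alpha u-u_\alpha)$ is
divergence free, and $Z^\alpha u-u_\alpha$ vanishes at $s=-1$. Testing
with this function gives $\|d(Z^\alpha u-u_\alpha)\|\le\|R_\alpha\|$. By
\eqref{eq:Lie},
\[
\|R_\alpha\|\lesssim\tau^C\sum_{|\alpha'|<|\alpha|}
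\nu^{|\alpha|-|\alpha'|-1}\|dZ^{\alpha'}u\| .
\]
Induction, using $\nu\ge\tau^C$, yields
\begin{equation}\label{eq:tangential}
\|dZ^\alpha u\|\lesssim\cD_{|\alpha|},\qquad
\|X_\alpha\|\lesssim\tau^C\cD_{|\alpha|-1}\qquad(1\le|\alpha|\le k+1).
\end{equation}

\emph{Step 3. The commutator.}
The function estimated in \eqref{eq:comm} is the trace of $-X_\alpha^s$ at
$s=-1$. The field $\mathcal L_{Z_i}X_\alpha$ is the difference of two
fields of the same kind: the one for $Z_iZ^\alpha$ and the datum $f$, and
the one for $Z_i$ and the datum $Z^\alpha f$. Its norm is therefore
$O(\tau^C\cD_l)$. Since $X_\alpha$ is divergence free, the same bound
holds for $\partial_sX_\alpha^s$ in $L^2(ds\,dp)$. The trace inequality in
$s$ gives
$\|X^s_\alpha(-1)\|_{L^2}^2\lesssim\tau^C\cD_{l-1}\cD_l\le
\tau^C\nu^{-1}\cD_l^2$.

\emph{Step 4. Normal derivatives.}
By \eqref{eq:forms} and \eqref{eq:tangential}, the right side of
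\eqref{eq:ext} controls $\|u_s\|_{k,\nu}$ in $L^2_s$ and $\|u\|_{k,\nu}$
in $L^\infty_s$. Since $\mathsf A^{ss}\ge\tau^{-C}$, the equation
expresses $u_{ss}$ through derivatives of order at most two, at most one
of which is in $s$. We obtain in turn $\|u_{ss}\|_{k-2,\nu}$ in $L^2_s$,
then $\|u_s\|_{k-2,\nu}$ in $L^\infty_s$, and finally
$\|u_{ss}\|_{k-3,\nu}$ in $L^\infty_s$. This proves \eqref{eq:ext}.

The metric of the collar is analytic in $y$. For complex $w$ as in the
statement, $\mathsf A$ is therefore a small relative perturbation of the
form for $\operatorname{Re}w$. The Lax--Milgram lemma gives a solution
holomorphic in $w$. Steps~2 and~4 then apply, with the norms of
$\operatorname{Re}w$ and larger constants.
\end{proof}

In particular, if $w$ and $f$ are tempered, then so is $\cG f$. Repeated
use of the equation also shows that all derivatives of $\tilde f$ in
$(y,p)$ obey tempered bounds on $\{w\le y\le0\}$.

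\subsection{The flux in the thin zone}

Fix a cutoff $\eta(z)$ that is supported in the interior of the neck and
equals one near $K$. Put $\ell=(\log\tau)^2$, so that $e^{-\ell}\approx0$.

\begin{lemma}\label{lem:barrier}
There is a fixed function $\Theta\ge1$, superharmonic in every $\Omega_w$
and satisfying the bottom condition, that is bounded on $\Omega^\circ$ and
equals $|y|+O(1)$ on the rest of $\Omega_w$. If $|f|\le|w|^{1/2}$, then
$|\tilde f|\lesssim\Theta^{1/2}$.
\end{lemma}

\begin{proof}
For small $r$ one has $\Delta y=O(1/r)$ and $\Delta r\ge1/(2r)$. Thus
$-y-C'r$ is superharmonic near $\bc$ if $C'$ is large. Multiply it by
$\eta(z)\chi_0(8r)$. Outside a fixed neighbourhood of $\bc(K)$, the
product has bounded Laplacian on $\Omega_w$, because $y\ge-1/d-1$ there.
Adding $C''(C'''-x_3^2)$ gives $\Theta$. The function $\Theta^{1/2}$ is
also superharmonic, and the maximum principle gives the last assertion.
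\end{proof}

\begin{lemma}\label{lem:thin}
Let $w=-\Lambda$ be tempered and independent of $\theta$ on the neck, with
$|\Lambda-\Lambda_0|\lesssim\log\tau$. Let $f$ be tempered, with
$f\approx\bar f$ on $\cT$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Over $\cT$, for $w\le y\le-\ell$, one has
$-\partial_y\tilde f\approx\cG f\approx\overline{\cG f}$.
\item On $\cT$, one has $|\cG f|\preceq C\tau^{-1}\|f\|_\infty$.
\item If $f\succeq0$ and $f\approx\chi f$, then
$\cG f\preceq C\tau^{-1}f$ on all of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=\tilde f$ and fix $z$ in the thin zone, where $\Lambda\ge\tau/6$.
By \eqref{eq:neckform} and the bounds on second derivatives,
\begin{equation}\label{eq:planar}
|u_{yy}+u_{\theta\theta}|\le\tau^Ce^y\qquad(w\le y\le0).
\end{equation}
Averaging in $\theta$, integrating in $y$ and using \eqref{eq:flux} gives
\begin{equation}\label{eq:mean}
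\bar u_y=-\overline{\cG f}+O(\tau^Ce^y),\qquad
(\Lambda-\ell)\overline{\cG f}=\bar f-\bar u|_{y=-\ell}+O(\tau^Ce^{-\ell}).
\end{equation}
The function $\mathsf n(y)=\int|u-\bar u|^2d\theta$ satisfies
$\mathsf n''\ge\mathsf n-\tau^Ce^{2y}$, with $\mathsf n(w)\approx0$ and
$\mathsf n(0)\le\tau^C$. Hence
$\mathsf n\le\mathsf n(w)+\tau^C(2e^y-e^{2y})$. Interpolation with the
$C^2$ bound shows that $u-\bar u$ and its $y$ derivative are $\approx0$
for $y\le-\ell$. This proves (i). Part (ii) follows from \eqref{eq:mean}
and the maximum principle.

In (iii) we have $u\succeq0$, so \eqref{eq:mean} gives the claim on $\cT$.
The tempered function $f_1=\chi(f+\|f_-\|_\infty)$ is nonnegative and
vanishes outside $\cT$. Thus $\cG f\approx\cG f_1\le0$ outside $\cT$.
\end{proof}

We also need a bound with derivatives for the reference operator
$\cG_0=\cG_{-\Lambda_0}$. Fix $M_0\ge2$ so large that
Lemma~\ref{lem:elliptic} applies to $w=-\Lambda_0$ with $\nu=\tau^{M_0}$.
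For functions $\varsigma(z)$ on $\R$, put
\[
[\varsigma]_k=\sum_{j\le k}\tau^{-jM_0}\|\partial_z^j\varsigma\|_\infty,
\qquad
\mathcal R\varsigma=\chi\bigl(f-\Lambda_0\overline{\cG_0f}\bigr),
\quad\text{where }f=\eta\Lambda_0^{1/2}\varsigma .
\]

\begin{lemma}\label{lem:R}
There is $n_0$ such that, for every $k$,
\[
|\mathcal R\varsigma|\lesssim\chi\,(\log\tau)\,[\varsigma]_{n_0},\qquad
[\mathcal R\varsigma]_k\lesssim\tau^{1/16}[\varsigma]_{k+n_0}.
\]
\end{lemma}

\begin{proof}
The proof of \eqref{eq:mean} uses only two derivatives of $\tilde f$. By
\eqref{eq:ext}, its error is therefore $O(\tau^Ce^{-\ell}[\varsigma]_n)$
for a fixed $n$. Up to such an error,
\[
f-\Lambda_0\overline{\cG_0f}
=\frac{\Lambda_0\,\bar u|_{y=-\ell}-\ell f}{\Lambda_0-\ell}
\quad\text{on }\cT .
\]
Lemma~\ref{lem:barrier} gives
$|\bar u|_{y=-\ell}|\lesssim\ell^{1/2}\|\varsigma\|_\infty$. This proves
the first bound, with $n$ derivatives.

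After increasing $n$, \eqref{eq:ext} also gives
$[\mathcal R\varsigma]_l\lesssim\tau^C[\varsigma]_{l+n}$ for every $l$,
with $C$ independent of $l$. Let $\varsigma=\sum_{j\ge0}\varsigma_j$ be the
Littlewood--Paley decomposition in the variable $\tau^{M_0}z$.
Interpolation between the orders $0$ and $l$ gives
\[
[\mathcal R\varsigma_j]_k\lesssim(\log\tau)\,\tau^{Ck/l}\,2^{j(k+n)}
\|\varsigma_j\|_\infty
\lesssim(\log\tau)\,\tau^{Ck/l}\,2^{-j}[\varsigma]_{k+n+1}.
\]
Choose $l$ large, sum in $j$, and put $n_0=n+1$.
\end{proof}

\section{Boundary dynamics and the approximate solution}\label{sec:dyn}

\subsection{The boundary equations}

A \emph{state} is a pair $W=(w,\psi)$ of functions on $\Sigma$. Put
$\phi=\tilde\psi$ and $v=\nabla\phi$. In the collar write
$v=v^y\partial_y+V$, with $V$ tangent to the level sets of $y$. On
$\Gamma_w$ define
\begin{equation*}
q=-\cG\psi=J(v^y-Vw),\qquad \gamma=q/J,\qquad
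H=\tfrac12|v|^2+gx_3,\qquad \beta=-\cG H .
\end{equation*}
The pressure of the state and its Taylor coefficients are
\begin{equation*}
\mathsf p=\tilde H-\tfrac12|v|^2-gx_3,\qquad
B=\partial_y\mathsf p|_{\Gamma_w},\qquad b=B/J .
\end{equation*}
A path of states solves \eqref{eq:ww} exactly when the residuals
\begin{equation}\label{eq:res}
\mathsf K=J\dot w-q,\qquad \mathsf L=\dot\psi-\phi_y\dot w+H
\end{equation}
vanish.

\begin{lemma}\label{lem:lin}
For a variation $(\delta w,\delta\psi)$, put $\sigma=J\delta w$ and
$\varphi=\phi_y\delta w-\delta\psi$. Then
\begin{align}
\delta q&=\cG\varphi-\dv(\sigma V),\label{eq:dq}\\
\delta\mathsf K&=\dot\sigma+\dv(\sigma V)-\cG\varphi,\notag\\
\delta\mathsf L&=-(\dot\varphi+V\varphi+b\sigma)
+J^{-1}\bigl(\mathsf K\,\partial_y\tilde\varphi
+\sigma\,\partial_y\tilde{\mathsf L}\bigr).\notag
\end{align}
\end{lemma}

\begin{proof}
The Eulerian variation of $\phi$ is $-\tilde\varphi$. Vary
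$q=J(v^y-Vw)$ and use $\partial_y(Jv^y)+\dv(JV)=0$ to obtain
\eqref{eq:dq}. Since $\delta(J\dot w)=\dot\sigma$, the second identity
follows.

Next, $\mathsf L$ is the trace of $\phi_t+\frac12|v|^2+gx_3$. This
function equals $\tilde{\mathsf L}-\mathsf p$ in $\Omega_w$. Hence
\[
\delta\mathsf L=-(\partial_t+v\cdot\nabla)\tilde\varphi
+\delta w\,(\partial_y\tilde{\mathsf L}-B).
\]
Finally, the chain rule gives
$\dot\varphi+V\varphi=(\partial_t+v\cdot\nabla)\tilde\varphi
+J^{-1}\mathsf K\,\partial_y\tilde\varphi$.
\end{proof}

\subsection{The approximate solution}\label{sec:approx}

Fix $m_0\in C_c^\infty(\R)$, positive on $K$ and supported in
$\{\eta=1\}$.

\begin{proposition}\label{prop:approx}
For large $\tau_0$ there are functions $Q$ and $m$ of
$(\tau,z)\in[\tau_0,\infty)\times\R$, supported in
$\operatorname{supp}m_0$, with the following properties. Put
\begin{equation}\label{eq:Wa}
A=e^{-2/d}+2\int_0^tQ\,dt',\qquad \Lambda=-\tfrac12\log A,\qquad
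W^a=(w^a,\psi^a)=(-\Lambda,-m\Lambda^{1/2}).
\end{equation}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $W^a$ and $\partial_\tau W^a$ are tempered. Uniformly in $\tau_0$,
\[
Q\asymp\chi\tau^{-1/2},\quad A\asymp e^{-2/d}+t\tau^{-1/2},\quad
0\le\partial_\tau\Lambda=tQ/A\lesssim1,\quad
[\Lambda-\Lambda_0]_1\lesssim\log\tau .
\]
\item One has $m(\tau_0)=m_0$. The derivative $\partial_\tau m$ vanishes
where $\chi=0$, and $[\partial_\tau m]_1\lesssim\tau^{-11/8}$ uniformly in
$\tau_0$. Thus $m$ converges uniformly to a continuous function $m_*$.
Moreover, $Q=\chi\Lambda_0^{-1/2}(m_*+o(1))$ uniformly in $z$.
\item At the state $W^a$ one has $\chi q\approx Q$,
$\omega\mathsf K\approx0$ and $t\mathsf L\approx0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. A fixed point.}
Put $\epsilon_0=1/(16n_0)$ and
$S=\chi_0(\tau^{-M_0-\epsilon_0}|D_z|)$. Then
\begin{equation}\label{eq:S}
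[S\mu]_{k+j}\lesssim\tau^{j\epsilon_0}[\mu]_k,\qquad
[\mu-S\mu]_0\lesssim\tau^{-j\epsilon_0}[\mu]_j .
\end{equation}
Let $\mu(\tau)$ be a continuous family of continuous functions, supported
in $\operatorname{supp}m_0$, with $|\mu|\le\tau_0^{-1/4}$. Define
\[
\varsigma=m_0+S\mu,\qquad f=\eta\Lambda_0^{1/2}\varsigma,\qquad
Q=\chi\overline{\cG_0f},\qquad Y=\mathcal R\varsigma=\chi f-\Lambda_0Q .
\]
Define $A$ and $\Lambda$ by \eqref{eq:Wa}, and set
\begin{equation}\label{eq:Phi}
m=m_0-\int_{\tau_0}^\tau\frac{Y\,\partial_\tau\Lambda}{2\Lambda^{3/2}}\,d\tau',
\qquad
\Phi(\mu)=\frac{m\Lambda^{1/2}-(\Lambda-\Lambda_0)Q}{\Lambda_0^{1/2}}-m_0 .
\end{equation}
Lemma~\ref{lem:R} gives $|Y|\lesssim\chi\tau^{1/8}$. Since $m_0$ is
bounded below on $\cT$ for large $\tau_0$,
\begin{equation}\label{eq:Q}
Q=\chi\Lambda_0^{-1/2}\bigl(\varsigma+O(\tau^{-3/8})\bigr)
\asymp\chi\tau^{-1/2}.
\end{equation}
If $\tau d\le5/2$, then $\chi=1$ at all times in $[\tau,6\tau/5]$.
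Otherwise $e^{-2/d}\ge t^{4/5}$. In both cases
$A\asymp A_1:=e^{-2/d}+t\tau^{-1/2}$. It follows that
\[
0\le\partial_\tau\Lambda\lesssim1,\qquad
0\le\Lambda-\Lambda_0\lesssim\log\tau,\qquad
(1-\chi)(\Lambda-\Lambda_0)=O(t^{1/3}).
\]
Consequently $|\partial_\tau m|\lesssim\tau^{-11/8}$ and
\begin{equation}\label{eq:Phism}
\Phi(\mu)=m-m_0+O(\tau^{-1}\log\tau)=O(\tau_0^{-3/8}).
\end{equation}
Now change $\mu$ by at most $\delta$. Then $Y$ changes by
$O(\delta\chi\tau^{1/8})$, and $Q$ changes by $O(\delta Q)$. Hence
$\Lambda$ and $\partial_\tau\Lambda$ change by $O(\delta)$, and only on
$\cT$. So $\Phi(\mu)$ changes by $O(\delta\tau_0^{-3/8})$. For large
$\tau_0$, $\Phi$ is a contraction. Let $\mu$ be its fixed point.

\emph{Step 2. Derivative bounds.}
Fix $k$, and suppose that for some $a\ge0$
\begin{equation}\label{eq:boot}
[S\mu]_k+\tau^{-1/16}[S\mu]_{k+n_0}\lesssim\tau^a\qquad(\tau\ge\tau_0).
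\end{equation}
By \eqref{eq:S} this holds with $a=k\epsilon_0$. Lemma~\ref{lem:R} shows
that the bounded functions $\tau^{-1/8}Y$ and $\tau^{1/2}Q$ have
$[\,\cdot\,]_k$ norms $O(\tau^a)$. The same is true of $A/A_1$, because
\[
\int_0^tQ\,dt'=t\int_\tau^\infty e^{\tau-\tau'}Q(\tau')\,d\tau'
\]
and the exponential absorbs the change of norm between $\tau'$ and
$\tau$. The product and composition inequalities in $C^k$ are linear in
the highest norm. They give the same bound for $\partial_\tau\Lambda$ and
for $(\Lambda-\Lambda_0)/\log\tau$, with an additional positive power of
$t$ where $\chi\ne1$. They also give
$[\partial_\tau m]_k\lesssim\tau^{a-11/8}$. The norms $[\,\cdot\,]_k$
decrease in $\tau$, so integration in \eqref{eq:Phi} yields
\[
[\mu]_k=[\Phi(\mu)]_k\lesssim\tau^{\max(a-1/4,\,0)} .
\]
By \eqref{eq:S}, this improves the exponent in \eqref{eq:boot}. After
finitely many repetitions, $[\mu]_k\lesssim1$ uniformly in $\tau_0$. Since
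$k$ is arbitrary, $S\mu\approx\mu$. Parts (i) and (ii) now follow, the
last assertion from \eqref{eq:Q} and \eqref{eq:Phism}. With
$P=m\Lambda^{1/2}$, the fixed point equation gives
\begin{equation}\label{eq:Pf}
f\approx P-(\Lambda-\Lambda_0)Q .
\end{equation}

\emph{Step 3. The true flux.}
Here $q=\cG_{w^a}P$. The domain $\Omega_{w^a}$ contains
$\Omega_{-\Lambda_0}$. Let $f_1$ be the trace of $\tilde P$ on
$\Gamma_{-\Lambda_0}$, which is tempered. By Lemma~\ref{lem:thin}(i) and
$(1-\chi)(\Lambda-\Lambda_0)\approx0$,
\[
f_1\approx P-(\Lambda-\Lambda_0)\chi\bar q\quad\text{on }\Sigma,\qquad
\cG_0f_1\approx q\approx\bar q\quad\text{on }\cT .
\]
Thus $f_1-f\approx(\Lambda-\Lambda_0)(Q-\chi\bar q)$. Applying
Lemma~\ref{lem:thin}(ii) to $\cG_0(f_1-f)$ gives
\[
\|Q-\chi\bar q\|_\infty\preceq
C\tau^{-1}(\log\tau)\|Q-\chi\bar q\|_\infty .
\]
Hence $\chi q\approx Q$.

\emph{Step 4. The residuals.}
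On $\cT$ one has $J/A\approx1$, $\phi_\theta=0$ and $\phi_y\approx q$.
Where $\chi\ne1$, any tempered multiple of $\omega$ is $\approx0$ by
\eqref{eq:zones}. Since $\dot w^a=Q/A$, we obtain
$\omega\mathsf K\approx0$ and, on all of $\Sigma$,
\begin{equation}\label{eq:basic}
t\gamma\approx t\dot w^a=\partial_\tau\Lambda,\qquad
tH\approx\tfrac12tq\gamma\approx\tfrac12Q\,\partial_\tau\Lambda,\qquad
tV\approx0 .
\end{equation}
Equations \eqref{eq:Phi} and \eqref{eq:Pf} give
\[
t\dot\psi^a=\partial_\tau P=\frac{(P-Y)\,\partial_\tau\Lambda}{2\Lambda}
\approx\tfrac12Q\,\partial_\tau\Lambda .
\]
Therefore
$t\mathsf L\approx(\frac12-1+\frac12)Q\,\partial_\tau\Lambda=0$.
\end{proof}

\subsection{Dependence on the state}

From now on $W^a$ is fixed. Let $M$ be a large number, to be chosen last,
and put
\[
\lambda=\tau^M,\qquad
|f|_k=\bigl\|(\lambda+\sqrt{-\Delta_\Sigma})^kf\bigr\|_{L^2}
\asymp\|f\|_{k,\lambda}.
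\]
Exponents $C$ will not depend on $M$. These norms satisfy the
interpolation inequalities, and
\[
\lambda|f|_k\le|f|_{k+1},\qquad \|f\|_{C^j}\lesssim|f|_{j+2},\qquad
|ff'|_k\lesssim\|f\|_\infty|f'|_k+|f|_k\|f'\|_\infty .
\]
We look for a solution in the form
\begin{equation}\label{eq:ansatz}
W=(w^a+\omega\zeta,\ \psi^a+\varpi),\qquad U=(\zeta,\varpi),\qquad
\cF(U)=(\omega\mathsf K,\ t\mathsf L).
\end{equation}
Write $\bU=(U,\partial_\tau U)$. A quantity $\cN(\tau,\bU)$ is called
\emph{tame} if, for some $n$ and all large $\tau$, it is holomorphic on
$\{|\bU|_n<1\}$ and satisfies there
\[
|\cN|_k\lesssim\lambda^{k+n}+|\bU|_{k+n}\qquad\text{for all }k .
\]

\begin{lemma}\label{lem:tame}
For large $M$, the boundary quantities
\begin{equation}\label{eq:list}
q,\quad \phi_y,\quad \iota,\quad (J/A_0)^{\pm1},\quad t\gamma,\quad tV,\quad
tH,\quad t\beta,\quad tB,\quad t\nabla v,\quad t\cG\gamma,
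\end{equation}
their $\tau$ derivatives, and $\cF$ are tame. For any tame $\cN$ there is
$n$ such that, whenever $|\bU|_n\le1$,
\begin{equation}\label{eq:tame}
|\cN(\bU)-\cN(0)|_k\lesssim|\bU|_{k+n},\qquad
|D^i\cN(\bU)[\bU_1,\dots,\bU_1]|_0\lesssim|\bU_1|_n^i\quad(i=1,2).
\end{equation}
\end{lemma}

\begin{proof}
First regard the quantities as functions of $U'=W-W^a$. Sums, products
and tangential derivatives of tame quantities are tame. So are the given
tempered functions if $M$ is large, and so are smooth functions of $p$ and
$e^w$ that are holomorphic in $e^w$.

Let $f$ be tame, and put $\nu=\lambda+|U'|_{k+1+n}^{1/(k+1)}$ with
$n\ge4$. Interpolation gives $|U'|_{j+n}\le\nu^j$ for $j\le k+1$, so
Lemma~\ref{lem:elliptic} applies. Since
$\|f\|_{k+1,\nu}\lesssim|f|_{k+1}+|U'|_{k+1+n}|f|_0$, estimate
\eqref{eq:ext} shows that the traces of $\partial_y^i\tilde f$, $i\le2$,
are tame. Each Cartesian derivative is $e^{-y}$ times a combination of
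coordinate derivatives, with coefficients of the type above. Moreover,
$A_0e^{-2w}$ and its inverse are tame, and $t=\omega^2A_0$. This proves
the tameness of \eqref{eq:list}.

Cauchy's inequality, applied along the directions
$\lambda^{-n-2}\partial_\tau W^a$ and $\partial_\tau U'$, shows that the
$\tau$ derivatives are tame. Substituting $U'=(\omega\zeta,\varpi)$
preserves tameness. For $\cF$, use
$\omega\mathsf K=(J/A_0)\,\omega^{-1}t\dot w-\omega q$, together with
\[
\omega^{-1}t\dot w=\omega QA_0/A-\partial_\tau\zeta
-\zeta\,\partial_\tau\log\omega .
\]

Finally, let $|\bU|_n=\delta\le\frac14$. The Schwarz lemma on the complex
line through $\bU$, on a disc of radius $1/(2\delta)$, gives
$|\cN(\bU)-\cN(0)|_k\lesssim\delta\lambda^{k+n}+|\bU|_{k+n}
\lesssim|\bU|_{k+2n}$. Cauchy's inequality bounds the $i$th differential by
$\lambda^n|\bU_1|_n^i\le|\bU_1|_{2n}^i$. Increasing $n$ proves
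\eqref{eq:tame}.
\end{proof}

We will need to differentiate some asymptotic identities in time.

\begin{lemma}\label{lem:diff}
Let $\cN$ be a polynomial in the quantities \eqref{eq:list}, evaluated at
$W^a$. If $\cN\approx0$ on $\Sigma$, then $\partial_\tau\cN\approx0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:approx}(iii),
$\partial_\tau W^a\approx-t(\gamma,\phi_y\gamma-H)$. Substituting this in
the chain rule gives $\partial_\tau\cN\approx\cN_1$, where $\cN_1$ is a
tame function of the state alone. As in the preceding proof,
$\partial_\tau\cN_1$ is tempered. Hence, for $\delta=\tau^{-N}$,
\[
|\cN_1(\tau)|\preceq\delta^{-1}|\cN(\tau+\delta)-\cN(\tau)|+\tau^C\delta
\preceq\tau^{C-N}.
\]
Since $N$ is arbitrary, $\cN_1\approx0$.
\end{proof}

\subsection{The pressure and the Taylor coefficient}

\begin{proposition}\label{prop:coef}
There is $C_1$ such that, for large $M$ and suitable $n$, every real $\bU$
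with $|\bU|_n\le1$ satisfies the following inequalities on $\Gamma_w$ for
large $\tau$:
\begin{gather}
\tau^{-C_1}\le tA_0b\le\tau^{C_1},\qquad \gamma^2\le\tfrac76b,\qquad
|\nabla v|\le\gamma+\frac1{t\tau},\label{eq:c1}\\
\dot b+4\gamma b\le\frac{C_1}{t\tau}\,b,\qquad
|\dot\gamma+2b|\le\frac{C_1}{t\tau}\,b^{1/2},\label{eq:c2}\\
|\cG\gamma|\le\frac{C_1}{t\tau}(1+\Xi),\qquad
\text{where }\Xi=\tau^{C_1}(1-\chi),\label{eq:c3}\\
t\|V\|_{C^1}+t\|\dot w-\gamma\|_{C^1}\le\lambda^{-1}.\label{eq:c4}
\end{gather}
\end{proposition}

\begin{proof}
Steps 1--3 concern the state $W^a$.

\emph{Step 1. Local identities.}
On the surface over $\cT$ we have $\phi_\theta=\phi_{\theta\theta}=0$.
Also $\phi_{yy}\approx0$ by \eqref{eq:planar}, and
$\phi_{y\theta}\approx0$ by Lemma~\ref{lem:thin}(i) and interpolation in
$\theta$. Therefore
\begin{equation}\label{eq:strain}
t\nabla v\approx t\gamma\,(\mathbf e_\theta\otimes\mathbf e_\theta
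-\mathbf e_r\otimes\mathbf e_r),\qquad
t\,\partial_y\bigl(\tfrac12|v|^2+gx_3\bigr)\approx-tq\gamma .
\end{equation}
Where $\chi\ne1$, both sides of each identity are $\approx0$. Since
$t\gamma\succeq0$, this gives the bound on $\nabla v$ in \eqref{eq:c1}.
Equation \eqref{eq:basic} gives \eqref{eq:c4}. Lemma~\ref{lem:thin}(ii)
gives \eqref{eq:c3} on $\cT$. Outside $\cT$, \eqref{eq:c3} holds because
$t\cG\gamma$ is tempered.

Next, $\iota\asymp1$ and $t\dot\iota\approx0$ on $\Sigma$, and
$\iota\approx1$ on $\cT$. For $f=tH$, the tangential term in
\eqref{eq:flux} is $\approx0$. Hence
\begin{equation}\label{eq:B}
t\iota\,\partial_y\tilde H\approx t\beta,\qquad
t\iota B\approx t(q\gamma+\beta).
\end{equation}
Apply Lemma~\ref{lem:thin} to $tH$, which is $O(\tau^{-1/2})$ by
\eqref{eq:basic}. We obtain
\begin{equation}\label{eq:beta}
|t\beta|\lesssim\tau^{-3/2}\quad\text{on }\cT,\qquad
t\beta\succeq-C\tau^{-1}tq\gamma\quad\text{on }\Sigma .
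\end{equation}

\emph{Step 2. A lower bound for the Taylor coefficient.}
Fix a closed ball $\mathcal B\subset\Omega^\circ$. Let $u_{\mathcal B}$ be
harmonic in $\Omega_w\setminus\mathcal B$, equal to one on $\mathcal B$
and to zero on $\Gamma_w$, with the bottom condition. We claim that
\begin{equation}\label{eq:hopf}
\partial_yu_{\mathcal B}\ge\tau^{-C}\quad\text{on }\Gamma_w .
\end{equation}
By Harnack's inequality, $u_{\mathcal B}$ is bounded below on each compact
subset of $\Omega_*:=\Omega_{-1/d}$, uniformly for large $\tau$. Fix a
small $r_1>0$. Where $d\ge r_1$ the surface is eventually independent of
time, and Hopf's lemma gives \eqref{eq:hopf}.

Let $d(z_0)\le r_1$. The radius $h=e^w$ is bounded in $C^2$, because
$h\approx e^{-1/d}$. If $r_1$ is small, then $h<r_1^2/2$ for
$|z-z_0|\le2r_1$. On $\{h<r<r_1^2,\ |z-z_0|<2r_1\}$ consider
\[
\mathsf w=\tau^{-C'}(y-w)+r-h-(z-z_0)^2 .
\]
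Here $|\Delta(y-w)|\le\tau^C/r$ and $\Delta r\ge1/(2r)$, while the last two
terms have bounded Laplacians. So $\mathsf w$ is subharmonic if $C'$ is
large and $r_1$ is small. It is nonpositive on $\Gamma_w$ and at the two
ends, and it is at most one on $\{r=r_1^2\}$. Thus
$u_{\mathcal B}\ge c\,\mathsf w$, with equality on $\Gamma_w\cap\{z=z_0\}$.
This proves \eqref{eq:hopf}.

We have $H\ge0$. Moreover, $tH\gtrsim\tau^{-1/2}$ on $\{\tau d\le1\}$, a
set of measure $\gtrsim1/\tau$. Harnack's inequality, Green's identity and
\eqref{eq:hopf} give
\[
\inf_{\mathcal B}\tilde H\gtrsim
\int_{\partial\mathcal B}\tilde H\,|\partial_{\mathbf n}u_{\mathcal B}|\,dS
=\int_\Sigma H\,\iota\,\partial_yu_{\mathcal B}\,dp\ge\tau^{-C}t^{-1}.
\]
By Lemma~\ref{lem:barrier}, $v$ is bounded on $\mathcal B$. So
$t\mathsf p\ge\tau^{-C}$ there. The pressure is superharmonic, vanishes on
$\Gamma_w$, and has outward normal derivative $g\ge0$ on the bottom. Hence
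$t\mathsf p\ge\tau^{-C}u_{\mathcal B}$, and
\begin{equation}\label{eq:Blow}
tB\ge\tau^{-C}.
\end{equation}
This gives the first part of \eqref{eq:c1}. By \eqref{eq:B},
\eqref{eq:beta} and \eqref{eq:Blow}, we have $q\gamma\le\frac98B$ for large
$\tau$. This gives the second part.

\emph{Step 3. Time derivatives.}
Equations \eqref{eq:dq} and \eqref{eq:basic}, together with
$t\mathsf L\approx0$, give $t\dot q\approx-t\beta$. Also
$t\dot J/J\approx2t\gamma$. Therefore
\begin{equation}\label{eq:qg}
t^2\partial_t(q\gamma)\approx-2t^2\gamma(q\gamma+\beta),\qquad
tJ(\dot\gamma+2b)\approx t(2B-2q\gamma-\beta).
\end{equation}
Where $\chi=1$, the last expression is $\approx t\beta=O(\tau^{-3/2})$,
while $JB\gtrsim q^2\asymp\tau^{-1}$. Elsewhere it is $O(\tau^C)$, while
$JB\ge\tau^{-C}t^{-1/3}$. In both cases it is
$O(\tau^{-1}(JB)^{1/2})$. This is the second inequality in \eqref{eq:c2}.

Apply \eqref{eq:dq} with $\psi$ replaced by $H$. This gives
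\[
\dot\beta=\cG(\dot w\,\partial_y\tilde H-\dot H)-\dv(J\dot w\,V_H),
\]
where $V_H$ is the part of $\nabla\tilde H$ tangent to the level sets of
$y$. The tempered factor $J\dot w$ is supported in $\cT$. There
$t^2V_H\approx0$, because $\partial_\theta(tH)\approx0$. By
Lemma~\ref{lem:diff}, $t^2\dot H\approx\frac12t^2\partial_t(q\gamma)$.
Thus
\[
t^2\dot\beta\approx\cG f,\qquad f=t^2\gamma(q\gamma+2\beta).
\]
By \eqref{eq:B} and \eqref{eq:beta}, $0\preceq f\preceq CtB$. Also
$f\approx\chi f$, and $f\approx\bar f$ on $\cT$ by
Lemma~\ref{lem:thin}(i). Lemma~\ref{lem:thin}(iii) therefore gives
$t^2\dot\beta\preceq C\tau^{-1}tB$. Differentiate the second identity in
\eqref{eq:B} by Lemma~\ref{lem:diff}, and use \eqref{eq:qg}. The result is
\[
t^2J(\dot b+4\gamma b)\approx t^2(\dot B+2\gamma B)
\approx\iota^{-1}t^2\dot\beta\preceq C\tau^{-1}tB .
\]
In view of \eqref{eq:Blow}, this is the first inequality in \eqref{eq:c2}.

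\emph{Step 4. Perturbation.}
The quantities $tB$, $tq\gamma$, $t\gamma$, $t\nabla v$, $t\cG\gamma$,
$tV$, $t(\dot w-\gamma)$, $t^2J(\dot b+4\gamma b)$ and
$tJ(\dot\gamma+2b)$ are tame. By \eqref{eq:tame}, for large $n$ they
differ from their values at $W^a$ by $O(\lambda^{-2})$ in $C^1$. The same
is true of $\log J$. This proves \eqref{eq:c4}. Since $tB$ and $JB$ are at
least $\tau^{-C}$, the other inequalities hold at $W^a$ with a margin
$\tau^{-C}$ once $C_1$ is increased. They therefore persist if $M$ is
large.
\end{proof}

\section{Linearized energy estimates}\label{sec:energy}

For families defined on $[\tau_1,\infty)$, put
\[
\|f\|_k=\sup_{\tau\ge\tau_1}|f(\tau)|_k,\qquad
\tn U_k=\|U\|_k+\|\partial_\tau U\|_k .
\]
All constants below are independent of the large number $\tau_1$. In this
section $U$ is real, all its norms $\tn U_k$ are finite, and
$\tn U_n\le1$. We study the system
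\begin{equation}\label{eq:linear}
\dot\sigma+\dv(\sigma V)-\cG\varphi=f_1,\qquad
\dot\varphi+V\varphi+b\sigma=f_2 .
\end{equation}

\subsection{An energy with logarithmic growth}

Define
\begin{equation}\label{eq:E}
E(\sigma,\varphi)^2=\cD(\varphi)+\int_\Sigma
\bigl(b\sigma^2-3\gamma\sigma\varphi+(3+\Xi)\varphi^2\bigr)\,dp .
\end{equation}
By \eqref{eq:c1}, $9\gamma^2\le\frac{21}2b<12b$. Hence
\[
E^2\asymp\cD(\varphi)+\int_\Sigma\bigl(b\sigma^2+(1+\Xi)\varphi^2\bigr)dp .
\]

\begin{proposition}\label{prop:energy}
If $M$ is large, smooth solutions of \eqref{eq:linear} satisfy
\[
\frac d{dt}E(\sigma,\varphi)\le\frac{C_2}{t\tau}E(\sigma,\varphi)
+E(f_1,f_2).
\]
\end{proposition}

\begin{proof}
By the Cauchy--Schwarz inequality for the form \eqref{eq:E}, the sources
contribute at most $2E(\sigma,\varphi)E(f_1,f_2)$ to the derivative of
$E^2$. We omit them below. Put $u=\tilde\varphi$.

If the domain is transported by $v$, that is, if $\dot w=\gamma$, then
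\[
\frac d{dt}\cD(\varphi)=2\int_\Sigma(\dot\varphi+V\varphi)\,\cG\varphi\,dp
-2\int_{\Omega_w}\nabla u\cdot(\nabla v)\nabla u\,dx .
\]
In general there is also the term $D_w\cD(\varphi)[\dot w-\gamma]$. The
derivative of the cross term in \eqref{eq:E} contains
$-3\int\gamma\varphi\,\cG\varphi\,dp$. Two applications of Green's identity
give
\[
\int_\Sigma\gamma\varphi\,\cG\varphi\,dp
=\int_{\Omega_w}\nabla(\tilde\gamma u)\cdot\nabla u\,dx
=\int_{\Omega_w}\tilde\gamma|\nabla u|^2dx
+\frac12\int_\Sigma\varphi^2\,\cG\gamma\,dp .
\]
The terms $\pm2\int b\sigma\,\cG\varphi\,dp$ cancel, and we obtain
\begin{equation}\label{eq:Eid}
\begin{split}
\frac d{dt}E^2\le{}&\int_{\Omega_w}(2|\nabla v|-3\tilde\gamma)|\nabla u|^2dx
+\int_\Sigma(\dot b+3\gamma b)\sigma^2dp\\
&-\int_\Sigma\bigl(3(\dot\gamma+2b)+2\Xi b\bigr)\sigma\varphi\,dp
+\int_\Sigma\bigl(\dot\Xi-\tfrac32\cG\gamma\bigr)\varphi^2dp+\mathsf R,
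\end{split}
\end{equation}
where
\[
\mathsf R=D_w\cD(\varphi)[\dot w-\gamma]+\int_\Sigma\Bigl(
(Vb-b\dv V)\sigma^2-3(V\gamma)\sigma\varphi
+\dv\bigl((3+\Xi)V\bigr)\varphi^2\Bigr)dp .
\]

The function $|\nabla v|$ is subharmonic, also after even reflection of
$\phi$ in the bottom. By \eqref{eq:c1} and the maximum principle,
$|\nabla v|\le\tilde\gamma+1/(t\tau)$ in $\Omega_w$. The first integral in
\eqref{eq:Eid} is therefore at most $3\cD(\varphi)/(t\tau)$.

Since $\gamma\ge-1/(t\tau)$, \eqref{eq:c2} bounds the second integral and
the term with $\dot\gamma+2b$ by $CE^2/(t\tau)$. On the support of $\Xi$
we have $tb^{1/2}\le\tau^C\omega\le\tau^Ct^{1/6}$, which controls the term
with $\Xi b$. The fourth integral is controlled by \eqref{eq:c3}, because
$\dot\Xi\le0$.

Finally, \eqref{eq:c1} and Lemma~\ref{lem:tame} give
$|\nabla b|\le\tau^Cb$ and
$|\nabla\gamma|\le\tau^C/A_0\le\tau^{C'}b^{1/2}$. By \eqref{eq:forms} and
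\eqref{eq:c4}, $|\mathsf R|\lesssim\tau^{C-M}t^{-1}E^2$.
\end{proof}

\subsection{Higher derivatives and the approximate inverse}

\begin{proposition}\label{prop:inverse}
For large $M$ there is $n$ with the following property. If $\tn U_n\le1$
and $f=\cF(U)$, then there is $U_1$ such that, for all $k$,
\begin{equation}\label{eq:inverse}
\tn{U_1}_k\lesssim\|f\|_{k+n}+\tn U_{k+n}\|f\|_n,\qquad
\|f+D\cF(U)U_1\|_0\lesssim\|f\|_n\tn{U_1}_n .
\end{equation}
\end{proposition}

\begin{proof}
We solve \eqref{eq:linear} with $(f_1,f_2)=(-\mathsf K,\mathsf L)$,
starting from $t=0$. The index $n$ will be increased finitely many times.

\emph{Step 1. Commutators.}
Fix $k\ge3$. Put $\nu=\lambda+\tn U_{k+1+n}^{1/(k+1)}$ and
\[
\mathcal E_l=\sum_{|\alpha|\le l}\nu^{l-|\alpha|}
E(\hat Z^\alpha\sigma,Z^\alpha\varphi)\qquad(l\le k).
\]
By interpolation and \eqref{eq:tame}, each of our tame quantities differs
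from its value at $W^a$ by $O(\lambda^{-1}\nu^j)$ in $C^{j+2}$, for
$j\le k$. Thus Lemma~\ref{lem:elliptic} applies, and
\[
|\nabla^{j+1}b|\lesssim\tau^C\nu^jb,\qquad
t\|V\|_{C^{j+2}}\lesssim\lambda^{-1}\nu^j\qquad(0\le j\le k).
\]
For $|\alpha|=l\le k$, the pair $(\hat Z^\alpha\sigma,Z^\alpha\varphi)$
solves \eqref{eq:linear} with the differentiated sources and three kinds
of commutators.

First, since $b^{1/2}\le\tau^C/t$, estimate \eqref{eq:comm} gives
\[
tE(\hat Z^\alpha\cG\varphi-\cG Z^\alpha\varphi,\,0)
\lesssim\tau^C\nu^{-1/2}\mathcal E_l .
\]
Second, let $R=Z^\alpha(b\sigma)-b\hat Z^\alpha\sigma$. The bounds on $b$
give $t\|R\|_{L^2}\lesssim\tau^C\mathcal E_{l-1}$ and
$t\|R\|_{H^1}\lesssim\tau^C\mathcal E_l$. By \eqref{eq:forms} and
interpolation, $tE(0,R)\lesssim\tau^C\nu^{-1/2}\mathcal E_l$.

Third, the transport commutators are combinations of
$\hat Z^{\alpha'}\sigma$ and $Z^{\alpha'}\varphi$ with $|\alpha'|\le l$.
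Their coefficients are $O(t^{-1}\lambda^{-1}\nu^{l-|\alpha'|})$ in $C^1$.
By \eqref{eq:forms}, their energy is
$O(t^{-1}\tau^C\lambda^{-1}\mathcal E_l)$.

\emph{Step 2. Integration from the singular time.}
The exponents above do not depend on $k$ or $M$. Fix $M$ so large that
$\tau^C\lambda^{-1/2}\le\tau^{-2}$. Since $\dot\nu\le0$ and
$tb^{1/2}\le\tau^C\omega$, Proposition~\ref{prop:energy} gives
\[
-\partial_\tau\mathcal E_k\le
\Bigl(\frac{C_2}\tau+\frac{C(k)}{\tau^2}\Bigr)\mathcal E_k
+C(k)\,\tau^C\|f\|_{k+1,\nu}.
\]
On a compact time interval, $b$ is positive and $\cG$ is a nonnegative
self-adjoint elliptic operator of order one. In the unknowns
$(b^{1/2}\sigma,(1+\cG)^{1/2}\varphi)$, the system \eqref{eq:linear} has a
pseudodifferential generator of order one that is skew-adjoint modulo
order zero. Its Cauchy problem therefore has a unique spatially smooth
solution \cite[Chapter~IV]{Tay}. Solve it with zero data at $\tau=\tau_2$,
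and let $\tau_2\to\infty$. By Gronwall's inequality these solutions
converge, and the limit satisfies
\begin{equation}\label{eq:gron}
\mathcal E_k(\tau)\lesssim\int_\tau^\infty(\tau')^{C+C_2}
\bigl(|f|_{k+1}+\tn U_{k+1+n}|f|_0\bigr)\,d\tau' .
\end{equation}
Because $\lambda|f|_j\le|f|_{j+1}$, a fixed increase of the indices
absorbs the power of $\tau'$ and makes the integral converge.

\emph{Step 3. Return to the original unknowns.}
Define $U_1=(\zeta_1,\varpi_1)$ by
\[
\zeta_1=\sigma/(\omega J),\qquad \varpi_1=\omega\phi_y\zeta_1-\varphi .
\]
By \eqref{eq:c1}, $(\omega J)^{-1}\le\tau^Cb^{1/2}$. Hence
$|U_1|_k\lesssim\tau^C\mathcal E_k$. The equations \eqref{eq:linear}
express $\partial_\tau U_1$ through $f$, $\cG\varphi$, and derivatives of
$\zeta_1$ and $\varphi$ of order at most one. The coefficients are tame,
because $t/(\omega J)=\omega A_0/J$ and $tb\sigma=\omega\,tB\,\zeta_1$.
Together with \eqref{eq:ext} and \eqref{eq:gron}, this proves the first
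bound in \eqref{eq:inverse}. By Lemma~\ref{lem:lin},
\[
f+D\cF(U)U_1=\Bigl(0,\ \frac{\omega A_0}J\,(\omega\mathsf K)\,
\partial_y\tilde\varphi
+\omega\zeta_1\,\partial_y\widetilde{t\mathsf L}\Bigr).
\]
The second bound now follows from \eqref{eq:ext}.
\end{proof}

\section{The exact solution and its singular limit}\label{sec:limit}

\subsection{Removal of the residual}

\begin{proposition}\label{prop:exact}
For large $\tau_1$ there is a smooth solution $W$ of
$\mathsf K=\mathsf L=0$ on $\tau\ge\tau_1$ such that
$\|W-W^a\|_{C^j}=O(\tau^{-N})$ for all $j$ and $N$. Each quantity in
\eqref{eq:list} is $\approx$ its value at $W^a$.
\end{proposition}

\begin{proof}
Fix $M$ and $n$ such that \eqref{eq:tame} and \eqref{eq:inverse} hold.
Since $\cF(0)\approx0$, all the norms $\|\cF(0)\|_k$ are finite and tend
to zero as $\tau_1\to\infty$. Thus
$\|\cF(U)\|_k\lesssim1+\tn U_{k+n}$.

Let $\Pi_N=\chi_0\bigl((\lambda+\sqrt{-\Delta_\Sigma})/N\bigr)$. Its
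$\tau$ derivative is a bounded multiplier, supported where
$\lambda+\sqrt{-\Delta_\Sigma}\asymp N$. Hence
\[
\tn{\Pi_NU}_{k+j}\lesssim N^j\tn U_k,\qquad
\tn{U-\Pi_NU}_k\lesssim N^{-j}\tn U_{k+j}.
\]
Take $N_0\ge2$, and define
\[
N_{i+1}=N_i^{3/2},\qquad U^0=0,\qquad f^i=\cF(U^i),\qquad
U^{i+1}=U^i+\Pi_{N_i}U_1^i,
\]
where $U_1^i$ is given by Proposition~\ref{prop:inverse}. We prove by
induction that
\begin{equation}\label{eq:ind}
\tn{U^i}_{2n}\le1,\qquad \|f^i\|_0\le N_i^{-60n}.
\end{equation}

Suppose that this holds up to the index $i$. For $j\le i$,
\eqref{eq:inverse} gives $\tn{U_1^j}_k\lesssim1+\tn{U^j}_{k+2n}$.
Therefore
\[
1+\tn{U^{j+1}}_k\le C(k)N_j^{2n}\bigl(1+\tn{U^j}_k\bigr)\qquad(k\ge2n).
\]
Since $N_0\cdots N_{i-1}\le N_i^2$ and $C(k)^i\lesssim N_i$, we obtain
$\tn{U^i}_k+\|f^i\|_k\lesssim N_i^{5n}$ for every $k$. The constants do
not depend on $i$, $N_0$ or $\tau_1$. Interpolation between the orders $0$
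and $10k$, followed by \eqref{eq:inverse}, gives
\begin{equation}\label{eq:small}
\|f^i\|_k\lesssim N_i^{-53n},\qquad \tn{U_1^i}_k\lesssim N_i^{-48n}
\qquad\text{for every }k .
\end{equation}
For large $N_0$, summing the increments gives the first part of
\eqref{eq:ind} at the index $i+1$. Taylor's formula, \eqref{eq:tame} and
\eqref{eq:inverse} give
\[
\|f^{i+1}\|_0\lesssim\|f^i\|_n\tn{U_1^i}_n
+\tn{U_1^i-\Pi_{N_i}U_1^i}_n+\tn{U_1^i}_n^2\lesssim N_i^{-96n}.
\]
For large $N_0$, this is at most $N_{i+1}^{-60n}=N_i^{-90n}$. Having fixed
$N_0$, choose $\tau_1$ so that \eqref{eq:ind} holds for $i=0$.

By \eqref{eq:small}, $U^i$ converges in every norm to a solution of
$\cF(U)=0$. Finiteness of all the norms $\tn U_k$ gives the decay of
$W-W^a$, and \eqref{eq:tame} gives the last assertion. Smoothness in time
follows by differentiating the equations
$\dot W=(\gamma,\phi_y\gamma-H)$.
\end{proof}

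\subsection{Proof of Theorem~\ref{thm:main}}

Choose $\delta_0>0$ small, and take
\[
m_0=(\mathfrak e/\pi)^{1/2}\chi_0(d/\delta_0).
\]
Then choose $\tau_0$ large in terms of $\delta_0$. Let $W$ be the solution
given by Proposition~\ref{prop:exact}, with $T=e^{-\tau_1}<\varepsilon$.
Put $\mathfrak e_*=\pi m_*^2$ on $K$. Since
$m_*-m_0=O(\tau_0^{-3/8})$, this function is positive and within
$\varepsilon$ of $\mathfrak e$. We verify the remaining assertions in
reversed time, as $t\downarrow0$.

\medskip
\emph{Step 1. Convergence away from the collapse set.}
Let $\delta>0$. On $\{d\ge\delta\}$, the state $W^a$ equals the smooth
pair $(-1/d,-m_*d^{-1/2})$ once $\tau\ge5/\delta$. By
Lemma~\ref{lem:barrier},
\begin{equation}\label{eq:phibd}
|\phi|\lesssim\Theta^{1/2}.
\end{equation}
Elliptic estimates then show that the potentials are precompact in
$C^\infty$, up to the boundary and locally away from $\bc(K)$. The
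difference of two limits is harmonic in $\Omega_*$, has zero boundary data
away from $\bc(K)$, and is $O(\Theta^{1/2})$. By the maximum principle it
is bounded by every positive multiple of $\Theta$, so it vanishes. Thus
$v$ converges to a limit $v_*$. The radius $h=e^w$ converges to
$e^{-1/d}$.

\medskip
\emph{Step 2. The rates.}
Where $\tau d\le5/2$, Proposition~\ref{prop:approx}(ii) gives
$\int_0^tQ\,dt'=tQ(1+o(1))$. Elsewhere $\partial_\tau\Lambda=O(t^{1/5})$.
Hence $\sup\partial_\tau\Lambda\to\frac12$. On $K$, where
$\Lambda_0=\tau/2$,
\[
h^2\sim A\sim2^{3/2}m_*\,t\tau^{-1/2},\qquad
t\gamma\approx\partial_\tau\Lambda\to\tfrac12 .
\]
This is \eqref{eq:law}, and it gives $|v|\sim q/h\sim h/(2t)$. Over $K$,
the $\theta$ derivatives of $w$ are $\approx0$, and the $z$ derivatives of
$h$ of order at most two are $O(\tau^Ch)$. This gives the assertion on the
curvature. Finally, \eqref{eq:strain} and the maximum principle give
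$t\|\nabla v\|_\infty\approx\sup\partial_\tau\Lambda\to\frac12$.

\medskip
\emph{Step 3. An upper bound for the energy.}
By Proposition~\ref{prop:approx}, $\Lambda=1/d$ outside $\cT$, and $m$ is
constant in time once $\tau\ge4/d$. Hence, for large $\tau_0$,
\begin{equation}\label{eq:mz}
|m|\le C,\qquad |\partial_zm|+|\partial_z\Lambda|\le C\Lambda^{M_0+1},
\end{equation}
with $C$ independent of $\delta_0$. Let $\varsigma$ be either $m$, with
$\delta=\delta_0$, or $\chi_0(d/\delta)m$, with $\delta<\delta_0$. Then
$\varsigma$ satisfies the bounds \eqref{eq:mz}, and
$\Lambda\gtrsim1/\delta$ on its support for large $\tau$. On
$\Omega_{w^a}$ use the competitor
\[
\varsigma\Lambda^{1/2}\,
\frac{(-y-\Lambda^{1/2})_+}{\Lambda-\Lambda^{1/2}} .
\]
In \eqref{eq:neckform}, its $y$ derivative contributes
$2\pi\varsigma^2\Lambda/(\Lambda-\Lambda^{1/2})$ per unit length. Its $z$
derivative contributes $O(\Lambda^Ce^{-2\sqrt\Lambda})$. By
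\eqref{eq:forms}, the Dirichlet forms for $w$ and $w^a$ agree up to a
factor $1+o(1)$. Therefore
\begin{equation}\label{eq:upper}
\limsup_{t\downarrow0}\tfrac12\cD(\varsigma\Lambda^{1/2})
\le\pi\int_{\{d\le4\delta\}}m_*^2\,dz+C\delta^{1/2},
\end{equation}
with $C$ independent of $\delta$ and $\delta_0$.

\medskip
\emph{Step 4. The defect measure.}
By \eqref{eq:upper} with $\varsigma=m$, the kinetic energy is bounded.
Step~1 then shows that $v\rightharpoonup v_*$ in $L^2$. It also shows that
every weak-$*$ limit point of $\frac12|v|^2dx$ has the form
$\frac12|v_*|^2dx+\mathfrak m$, with $\mathfrak m\ge0$ supported on
$\bc(K)$.

For $z\in K$, the Cauchy--Schwarz inequality and \eqref{eq:phibd} give
\[
\int_w^{-\ell}\phi_y^2\,dy\ge\frac{(|\psi|-C\ell^{1/2})^2}{|w|}
\longrightarrow m_*^2,
\]
uniformly in $\theta$ and $z$. The region of integration shrinks to the
point $\bc(z)$. Hence
$\mathfrak m\ge\bc_\#(\mathfrak e_*\mathbf 1_K\,dz)$.

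For the reverse inequality, split the boundary data as
\[
\psi=\chi_0(d/\delta)\psi^a+\bigl(1-\chi_0(d/\delta)\bigr)\psi^a
+(\psi-\psi^a).
\]
The energy of the last part tends to zero. For fixed $\delta$, the
extension $u$ of the middle part is uniformly bounded, and it vanishes on
$\Gamma_w$ near $\bc(K)$. For a cutoff $\eta_1$ supported near $\bc(K)$,
Caccioppoli's inequality gives
\[
\int\eta_1^2|\nabla u|^2dx\le4\|u\|_\infty^2\int|\nabla\eta_1|^2dx .
\]
A smooth arc in three dimensions has zero capacity. The right side can
therefore be made arbitrarily small with $\eta_1=1$ near $\bc(K)$. So only
the first part contributes to $\mathfrak m$. Letting $\delta\downarrow0$
in \eqref{eq:upper} shows that the mass of $\mathfrak m$ is at most
$\int_K\mathfrak e_*\,dz$. This proves the convergence in
\eqref{eq:defect}.

Finally, \eqref{eq:upper} with $\varsigma=m$ gives
\[
\tfrac12\int|v_*|^2dx\le\pi\int_{\{0<d\le4\delta_0\}}m_*^2\,dz
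+C\delta_0^{1/2}.
\]
By \eqref{eq:mz}, the right side tends to zero with $\delta_0$. Choosing
$\delta_0$ small and reversing time completes the proof. \qed

\end{document}
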